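\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\hol}{\operatorname{hol}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\saw}[1]{(\!(#1)\!)}

\title{Linear Independence of Almost All Seifert Homology Spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
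\begin{document}
\begin{abstract}
We show that, after discarding a set of density zero, the Seifert homology three-spheres are linearly independent in the homology cobordism group. We also show that two Seifert homology spheres with positive Fintushel-Stern invariant are homology cobordant only if they are diffeomorphic. Both results come from a new property of Yang-Mills theory: the mod $2$ count of flat $\SU(2)$-connections on a homology cobordism between Seifert spheres is invariant under Galois conjugation.
\end{abstract}
\maketitle

\section{Introduction}
Let $a_1,\dots,a_n\geq 2$ be pairwise coprime, with $n\geq 3$, and let $\Sigma(a_1,\dots,a_n)$ be the corresponding Seifert homology sphere, oriented as the link of a singularity. Much of what is known about the smooth homology cobordism group $\Theta^3_\Z$ was learned from these manifolds; see \cite{Savk}. This paper is about the relations among them. When are two of them homology cobordant, and which collections of them are linearly independent?

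Earlier answers are of two kinds. Stoffregen \cite{Sto} computed the chain local equivalence class of the $\mathrm{Pin}(2)$-equivariant Seiberg-Witten Floer spectrum of a Seifert sphere, and obtained obstructions finer than the invariants $d$ and $\bar\mu$. The involutive Heegaard Floer analogue of this class is also known \cite{DS}, and it detects a $\Z^\infty$-summand of $\Theta^3_\Z$ \cite{DHST}. These invariants are constant on many infinite families of distinct cobordism classes, such as $\Sigma(2,3,12k-7)$; see \cite{LS}.

The second kind of answer comes from instantons. Fintushel and Stern \cite{FS85} assigned to each Seifert sphere an odd integer $R$. By work of Furuta \cite{Fur} and Fintushel-Stern \cite{FS90}, spheres with $R>0$ are linearly independent provided that their products $a=a_1\cdots a_n$ are distinct. The product enters through the energy $1/4a$, which is also the value on these spheres, suitably oriented, of Daemi's invariant $\Gamma(1)$ \cite{Dae} and of the invariants $r_s$ of Nozaki-Sato-Taniguchi \cite{NST}. This energy does not record how $a$ factors.

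Fix $n$, and define the \emph{density} of a set of Seifert spheres to be the limit, as $B\to\infty$, of the proportion of pairwise coprime tuples in $[2,B]^n$ that it contains. A family with distinct products has density zero, by Erd\H{o}s's theorem on the multiplication table \cite{Erd}. Our main result is the following.

\begin{thm}\label{thm:main}
There is a set $\mathcal S$ of Seifert homology spheres which is linearly independent in $\Theta^3_\Z$ and which has density one for every $n\geq3$.
\end{thm}

The set $\mathcal S$ is described by an arithmetic condition in Definition \ref{def:comp}. Some spheres must be left out, since infinitely many bound contractible manifolds \cite{CH}.

\begin{cor}
For fixed $n$, the rank of the subgroup of $\Theta^3_\Z$ generated by the spheres $\Sigma(a_1,\dots,a_n)$ with all $a_i\leq B$ is asymptotic to the number of these spheres.
\end{cor}

The spheres with $R>0$ have density $1-1/(n-1)!$. For these we obtain a classification with no exceptions.

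\begin{thm}\label{thm:class}
Two Seifert homology spheres with $R>0$ are homology cobordant if and only if they are diffeomorphic.
\end{thm}

\begin{cor}\label{cor:ex}
The spheres $\Sigma(2,3,35)$ and $\Sigma(3,7,10)$ are not homology cobordant, although they have the same chain local equivalence class and the same invariants $r_s$.
\end{cor}

To prove these theorems we count flat connections. Let $W$ be a homology cobordism from $\Sigma$ to $\Sigma'$, and let $\M$ and $\M'$ be components of their irreducible $\SU(2)$ character varieties. Consider the flat connections on $W$ that restrict to a fixed point of $\M'$ and to any point of $\M$. These are the instantons of energy zero, so they are the solutions of a Fredholm problem. When its index is zero, they have a virtual count $\deg(\M,\M')\in\Z/2$. The component $\M$ is determined by the traces of the standard generators of $\pi_1(\Sigma)$, which are real cyclotomic numbers. Applying $\sigma\in\mathrm{Gal}(\bar\Q/\Q)$ to these traces defines a set $\sigma\M$, which is either another component or empty.

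\begin{thm}\label{thm:galoisintro}
Suppose that $\Sigma$ and $\Sigma'$ both have $n$ singular fibers, that $\M$ and $\M'$ have dimension $2n-6$, and that the pair $(\M,\M')$ has index zero and degree one. If $\sigma\M'$ is nonempty, then so is $\sigma\M$, and the pair $(\sigma\M,\sigma\M')$ has index zero and degree one.
\end{thm}

Nothing is assumed about $\pi_1(W)$, whose character variety may be singular, nonreduced and of positive dimension. The degree is defined using self-dual forms, on which the Galois group does not act. We show that it is nevertheless the degree of an algebraic zero-cycle. There are two reasons for this. At energy zero the anti-self-duality equations and the polynomial equations for a representation have comparable size. Moreover, the index bundle lies in the image of the Adams operation $\psi^2$, so its Stiefel-Whitney classes vanish.

A version of the argument of Furuta and Fintushel-Stern produces one pair of degree one. Galois invariance turns this into many pairs, and hence into many identities between indices. We then show that these identities almost always determine the $a_i$.

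Several of the ideas have antecedents. That instantons force flat connections to extend over homology cobordisms is shown in \cite{Dae} and \cite{NST}. Mares, Nozaki and Taniguchi \cite{MNT} took a Galois conjugate of one such extension, and used its volume to prove that graph manifolds do not generate $\Theta^3_\Z$. For Seifert spheres all such volumes vanish, and it is the virtual count that we have to conjugate. Our formula for the count is a real, mod $2$ relative of Siebert's formula for virtual classes \cite{Sie}, and the use of half of a set of algebraic equations is as in Borisov-Joyce \cite{BJ}. The Fintushel-Stern indices of higher Euler classes were applied to Seifert spheres by Lawson \cite{Law}. Relating solutions on a cylinder to holomorphic data on a ruled surface follows Guo \cite{Guo} and, for monopoles, Mrowka-Ozsv\'ath-Yu \cite{MOY}.

Section \ref{sec:segre} contains the real algebraic geometry that we need. Section \ref{sec:seif} describes the instantons of small energy on the cylinder over a Seifert sphere. In Section \ref{sec:flat} we define the degree, find a pair of degree one, and prove Theorem \ref{thm:galoisintro}. In Section \ref{sec:arith} we construct $\mathcal S$ and compute its density. Theorems \ref{thm:main} and \ref{thm:class} are proved in Section \ref{sec:app}. We write $f\asymp g$ if each of $f,g$ is bounded by a constant multiple of the other.

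\section{Segre numbers and real zero sets}\label{sec:segre}
Let $K$ be a field of characteristic zero and $V$ a smooth affine $K$-variety of dimension $d$. Let $\X\subset V$ be a nowhere dense subscheme, defined by polynomials $P=(P_1,\dots,P_m)$. By Hironaka's theorem there is a projective morphism $\pi:\tilde V\to V$ over $K$, with $\tilde V$ smooth, which is an isomorphism over $V-\X$ and for which the scheme $\pi^{-1}\X$ is a divisor $D=\sum m_iD_i$ with simple normal crossings. On each $D_i$ choose a zero-cycle $z_i$, defined over $K$, representing $c_1(\OO(D))^{d-1}\cap[D_i]$. We call
\[ s(\X)=\sum m_i\deg z_i \in \Z/2 \]
the \emph{Segre number} of $\X$. The $D_i$ need not be complete, so in general $s(\X)$ depends on these choices, which we regard as fixed. The point is that no embedding of $K$ has been used.

\begin{lem}\label{lem:segre}
Let $K\to\R$ be an embedding for which $\X(\R)$ is compact.
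\begin{enumerate}[(a)]
\item If $\X(\R)$ is empty, then $s(\X)=0$.
\item Let $\mathcal F$ be a real vector bundle of rank $r$ on a neighborhood of $\X(\R)$ in $V(\R)$, with total Stiefel-Whitney class $w(\mathcal F)=1$. Let $S$ be a smooth section with $|S|\asymp|P|$. If $r<d$, then $s(\X)=0$. If $r=d$, then $s(\X)$ is the mod $2$ number of zeros of a small generic perturbation of $S$.
\end{enumerate}
\end{lem}
\begin{proof}
Each $D_i(\R)$ is a closed manifold, since $\pi$ is proper. Let $\ell$ be the real line bundle on $\tilde V(\R)$ given by $\OO(D)$. The degree of a real zero-cycle is congruent to its number of real points, and passing to real points takes $c_1$ to $w_1$ \cite{BH}. Hence
\begin{equation}\label{eq:segre}
s(\X)=\sum m_i\,\langle w_1(\ell)^{d-1},[D_i(\R)]\rangle .
\end{equation}
This proves (a).

In suitable local coordinates on $\tilde V(\R)$, the canonical section $\sigma_D$ of $\ell$ is a monomial, and $|\pi^*S|\asymp|\pi^*P|\asymp|\sigma_D|$. By Taylor's theorem, applied one variable at a time, a smooth function bounded by a multiple of a monomial is divisible by it. So $\pi^*S=\iota(\sigma_D)$ for a smooth bundle map $\iota:\ell\to\pi^*\mathcal F$, and the lower bound shows that $\iota$ vanishes nowhere. Its cokernel $\mathcal Q$ has rank $r-1$ and $w(\mathcal Q)=(1+w_1(\ell))^{-1}$. Thus $w_{d-1}(\mathcal Q)=w_1(\ell)^{d-1}$.

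If $r<d$, this class is zero, and so is (\ref{eq:segre}). If $r=d$, the number of zeros is the relative mod $2$ Euler number of $(\mathcal F,S)$. It can be computed on $\tilde V(\R)$, because $\pi$ has mod $2$ degree one. There the relative Euler class is $e(\ell,\sigma_D)\,w_{d-1}(\mathcal Q)$. Since $e(\ell,\sigma_D)$ is dual to $\sum m_i[D_i(\R)]$, the result is (\ref{eq:segre}).
\end{proof}

\section{Instantons on Seifert spheres}\label{sec:seif}
\subsection{Flat connections and the Fintushel-Stern index}
In this section $\Sigma=\Sigma(a_1,\dots,a_n)$ and $a=a_1\cdots a_n$. Let $C$ be the base orbifold. Its orbifold line bundles are the powers of one bundle $L$ of degree $1/a$. The disk bundle $N$ of $L^{-1}$ is a negative definite orbifold with $n$ cone points and with boundary $\Sigma$, and the pullback of $L$ to $\Sigma$ is trivial.

Define $0<\omega_i<a_i$ by $\omega_i a/a_i\equiv-1 \bmod a_i$. Put $x_i=\omega_i/a_i$ and $x=(x_1,\dots,x_n)$. Then
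\begin{equation}\label{eq:b}
b=x_1+\dots+x_n+1/a
\end{equation}
is an integer, and
\[ \pi_1(\Sigma)=\langle g_1,\dots,g_n,h \mid h \text{ central},\ g_i^{a_i}=h^{\omega_i},\ g_1\cdots g_n=h^b\rangle. \]
For $j\geq0$, let $\M_j$ be the set of conjugacy classes of $\SU(2)$-representations with
\begin{equation}\label{eq:traces}
h=(-1)^j,\qquad \tr g_i=2\cos(\pi jx_i).
\end{equation}
If $\M_j$ meets $\M_k$, then $j\equiv\pm k \bmod a_i$ for each $i$. The set $\M_0$ consists of the trivial representation $\theta$. All other representations are irreducible, since $\pi_1(\Sigma)$ is perfect. We call $j$ \emph{full} if no $a_i$ divides it.

\begin{fact}[\cite{FS90},\cite{FuSt}]\label{fct:flat}
The set $\M_j$ is the moduli space of projectively flat unitary connections with fixed determinant on $\OO\oplus L^j\to C$. The nonempty $\M_j$ are the connected components of the character variety, and they are Morse-Bott critical manifolds of the Chern-Simons functional. If $j$ is full, then $\M_j$ is empty or has dimension $2n-6$.
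\end{fact}

For a connection $A$ on a rank two bundle we write $F_A$ for the trace-free part of the curvature. The \emph{energy} of $A$ is the Chern-Weil integral for $c_2-c_1^2/4$. Let $\saw{y}=y-\lfloor y\rfloor-\frac12$ for $y\notin\Z$, and $\saw{y}=0$ for $y\in\Z$. Set
\begin{equation}\label{eq:G}
G_j(x)=\sum_{i=1}^n\sum_{l=0}^{j-1}\big(\saw{lx_i}+\saw{(l+1)x_i}\big).
\end{equation}

\begin{fact}[\cite{FS85}]\label{fct:index}
Give $N$ a cylindrical end. For $j\geq 1$, the reducible instanton on $\OO\oplus L^j$ has limit $\theta$ and energy $j^2/4a$. The expected dimension of its moduli space is the odd integer
\[ R(j)=2j^2/a-3+\#\{i\mid a_i\nmid j\}+2G_j(x). \]
\end{fact}
In \cite{FS85} the last term is written $\sum_i\frac{2}{a_i}\sum_{k=1}^{a_i-1}\cot(\frac{\pi ka}{a_i^2})\cot(\frac{\pi k}{a_i})\sin^2(\frac{\pi jk}{a_i})$. The two forms agree by the finite Fourier expansion $\saw{lx_i}=\frac{1}{2a_i}\sum_{k=1}^{a_i-1}\cot(\frac{\pi ka}{a_i^2})\sin(\frac{2\pi kl}{a_i})$. The invariant $R$ of the Introduction is $R(1)=2b-3$; compare \cite{NZ}.

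An irreducible point of $\M_j$ extends to a projectively flat connection on $N$ with $H^2(N;\ad)=0$. By additivity of the index, the instantons on $\R\times\Sigma$ of energy $j^2/4a$ that run from $\M_j$ to $\theta$ therefore also have expected dimension $R(j)$. Here the limit is allowed to vary in $\M_j$.

\begin{defn}
Let $e=e(\Sigma)$ be the least $j\geq1$ with $R(j)>0$. Put $\kappa(\Sigma)=e^2/4a$ and $R_*(\Sigma)=R(e)$. We call $\Sigma$ \emph{tame} if $e^2\leq\min a_i$.
\end{defn}
A sphere with $R>0$ is tame, with $e=1$. Write $a_{\max}=\max a_i$. If $\Sigma$ is tame, then $e$ is full and $\kappa(\Sigma)<1/a_{\max}$.

\subsection{Instantons of small energy}
Let $i\eta$ be the connection form of a Chern connection on the circle bundle $\Sigma\to C$, and give $\Sigma$ the metric $\eta^2+g_C$. The product metric on $\R\times\Sigma$ is then Hermitian on the complement of the zero section in $L^{-1}$. We compactify this to an orbifold ruled surface $\bar N$, by adding sections $C_-$ and $C_+$ at $-\infty$ and $+\infty$. They satisfy $C_\pm^2=\pm1/a$.

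\begin{lem}\label{lem:small}
Let $A$ be an instanton on $\R\times\Sigma$ from $\alpha_-$ to $\alpha_+$, with energy $0<\kappa<1/a_{\max}$. Then there are integers $j_->j_+\geq0$ with $\alpha_\pm\in\M_{j_\pm}$ and $\kappa=(j_-^2-j_+^2)/4a$.
\end{lem}
\begin{proof}
We first extend $A$ holomorphically over $\bar N$. Tensor it with a connection $d+i\varphi(t)\eta$, where $\varphi$ is $0$ or $\frac12$ on each end, so that both limits have trivial holonomy along regular fibers. The curvature is of type $(1,1)$. The new limits are pulled back from projectively flat, hence semistable, bundles on $C$. By Fact \ref{fct:flat} the convergence to these limits is exponential.

In a local uniformizing chart along $C_\pm$, pull back by a $k$-fold cyclic cover branched along $C_\pm$. For large $k$, exponential convergence shows that the $\bar\partial$-operator extends over the branch locus with as many derivatives as we please. It therefore has local holomorphic frames, and averaging makes them invariant under the deck group. These frames define a holomorphic orbifold bundle $\mathcal E$ on $\bar N$. It has $c_2-c_1^2/4=\kappa$, and its restrictions to $C_\pm$ are the semistable bundles above.

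Choose a line subbundle of maximal degree on the generic fiber of $\bar N\to C$, and saturate it. We obtain an exact sequence
\[ 0\to\lambda\to\mathcal E\to\lambda'\otimes I\to0, \]
where $I$ is the ideal of a finite subscheme. Let $\Delta=c_1(\lambda')-c_1(\lambda)$, and define integers $j_\pm$ by $\Delta\cdot C_\pm=j_\pm/a$. Semistability gives $j_\pm\geq0$. The classes $C_\pm$ form an orthogonal basis of $H_2(\bar N;\Q)$, so
\[ \kappa=-\Delta^2/4+\mathrm{length}(\OO/I)=(j_-^2-j_+^2)/4a+\mathrm{length}(\OO/I). \]
The fiber class is $a(C_+-C_-)$, and $\Delta$ is nonpositive on it by the choice of $\lambda$. Thus $j_-\geq j_+$. A nonzero orbifold length is at least $1/a_{\max}$, so $I=\OO$ and $j_->j_+$. Topologically $\mathcal E|_{C_\pm}$ is now $\lambda\otimes(\OO\oplus L^{j_\pm})$, and so $\alpha_\pm\in\M_{j_\pm}$.
\end{proof}

\begin{cor}\label{cor:chain}
Let $\Sigma$ be tame, and consider a broken instanton on $\R\times\Sigma$ with total energy in $(0,\kappa(\Sigma)]$. It does not begin at $\theta$. If it ends at $\theta$, then for some $1\leq j\leq e$ it begins in $\M_j$ and has energy $j^2/4a$.
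\end{cor}
\begin{proof}
Lemma \ref{lem:small} applies to each nonconstant piece, and gives $j_-+j_+\leq j_-^2-j_+^2\leq e^2<a_{\max}$. In particular $a_{\max}\nmid j_-$, so no piece begins at $\theta$. Suppose that a piece ends in $\M_k$ with $0\leq k\leq e$. Then $j_+\equiv\pm k\bmod a_{\max}$ and $j_++k<e^2/2+e<a_{\max}$, so $j_+=k$. The second claim follows by induction, starting from the last piece with $k=0$.
\end{proof}

\section{Flat connections on homology cobordisms}\label{sec:flat}
\subsection{The degree}
Throughout this section $W$ is a compact, connected, oriented, smooth four-manifold with $H_1(W;\Z)=H_2(W;\Z)=0$, whose boundary components are Seifert spheres of either orientation. A component $-\Sigma$ is \emph{incoming} and a component $\Sigma'$ is \emph{outgoing}. Data belonging to $\Sigma'$ carry a prime. We use the Fredholm, compactness, perturbation and gluing theory of instantons with Morse-Bott limits, for which see \cite{MMR}, \cite[Chapters 4 and 5]{Don} and \cite{Fuk}.

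Fix an incoming component $-\Sigma$. Let $Z$ be $N\cup_\Sigma W$, with cylindrical ends attached to the remaining boundary. This orbifold is negative definite and has perfect fundamental group. Its line bundles are the powers of $L$, extended trivially over $W$. We consider connections on $E_j=\OO\oplus L^j$ with a fixed determinant that is trivial outside $N$, modulo gauge transformations of determinant one.

Let $\Sigma'$ be an outgoing component. Let $j$ and $j'$ be full for $\Sigma$ and $\Sigma'$ respectively, with
\begin{equation}\label{eq:cs}
\M'_{j'}\neq\emptyset,\qquad j^2/4a\equiv j'^2/4a' \bmod \Z.
\end{equation}
Fix a representation $\beta$ in $\M'_{j'}$. Let $\B$ be the space of gauge equivalence classes of connections on $E_j$ that have energy zero, converge to $\beta$ on the end $\Sigma'$, and converge to $\theta$ on the other ends. We complete $\B$ in a Sobolev norm with many derivatives and a small exponential weight. All its points are irreducible, and $A\mapsto F_A^+$ is a Fredholm section over it. Since the energy is zero,
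\begin{equation}\label{eq:iso}
\|F_A^+\|_{L^2}=\|F_A^-\|_{L^2}\qquad\text{for all }A\in\B.
\end{equation}
So the zero set $X$ of the section consists of projectively flat connections. It is the compact space of homomorphisms $\pi_1(W)\to\SU(2)$ that equal $\beta$ on $\Sigma'$, lie in $\M_j$ on $\Sigma$, and are trivial on the rest of $\partial W$.

To find the index, attach a path from $\beta$ to $\theta$ to the end $\Sigma'$, and recall that one unit of energy contributes $8$. Fact \ref{fct:index} then gives
\begin{equation}\label{eq:ind}
\ind(j,j')=n-n'+2G_j(x)-2G_{j'}(x').
\end{equation}
If $A\in X$, the Atiyah-Patodi-Singer theorem also expresses the index as
\[ \tfrac12\big(\dim\M_j-\dim\M'_{j'}-\mathrm{sign}(Z;\ad A)\big). \]
Reversing the orientation of $Z$ changes neither $\B$ nor $X$. Call the index of the reversed problem $\overline{\ind}(j,j')$. Then
\begin{equation}\label{eq:sum}
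\ind(j,j')+\overline{\ind}(j,j')=2(n-n')\qquad\text{if }X\neq\emptyset.
\end{equation}

\begin{defn}
If $\ind(j,j')=0$, the \emph{degree} $\deg(j,j')\in\Z/2$ is the number of zeros of a small generic perturbation of the section $F^+$ over $\B$.
\end{defn}
If $\beta$ is allowed to vary, the perturbed zero sets form a closed manifold mapping to the connected manifold $\M'_{j'}$, and $\deg(j,j')$ is the mod $2$ degree of this map. So the index and the degree depend on $\beta$ and $j'$ only through $\M'_{j'}$.

\subsection{A pair of degree one}
\begin{prop}\label{prop:exist}
Suppose that all components of $\partial W$ are tame, that $\Sigma$ minimizes $\kappa$ among them, and that $\Sigma$ maximizes $R_*$ among the minimizers. Let $\Sigma'_1,\dots,\Sigma'_r$ be the outgoing components that have the same $\kappa$ and $R_*$ as $\Sigma$, and for which $\M_{e_l}(\Sigma'_l)\neq\emptyset$, where $e_l=e(\Sigma'_l)$. Write $\deg_l$ for the degree defined using $\Sigma'_l$. Then there are $\epsilon_l\in\Z/2$ such that:
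\begin{enumerate}[(a)]
\item $\sum_l\epsilon_l\deg_l(e,e_l)=1$;
\item $\sum_l\epsilon_l\deg_l(j,e_l)=0$ if $j$ is full, $j^2\equiv e^2\bmod 4a$, $G_j(x)=G_e(x)$, and $\M_j\neq\M_e$.
\end{enumerate}
\end{prop}
\begin{proof}
Put $\kappa=\kappa(\Sigma)$ and $R_*(\Sigma)=2k+1$. Let $j$ be $e$, or as in (b); only finitely many adjoint bundles occur. The indices $\ind(j,e_l)$ vanish by (\ref{eq:ind}). Let $M$ be the moduli space of instantons on $E_j$ of energy $\kappa$, with all limits trivial. It has expected dimension $2k+1$.

On the cylinder over each end, choose a small holonomy perturbation which vanishes near the flat connections and makes all trajectories of energy at most $\kappa$ regular. As the perturbation tends to zero, these trajectories converge to broken instantons with the same energy and the same limiting components. So for a small perturbation they satisfy the conclusions of Corollary \ref{cor:chain}. In particular, none begins at $\theta$. Those that end at $\theta$ and have energy less than $\kappa(\Sigma')$ lie in moduli spaces of negative dimension, by the definition of $e'$, and so do not exist either. It follows that a trajectory of energy at most $\kappa$ on $\R\times\Sigma'$ can end at $\theta$ only if $\kappa(\Sigma')=\kappa$. In that case it has energy exactly $\kappa$ and begins in $\M'_{e'}$. Such trajectories cannot break, since the last piece would have smaller energy. Modulo translation they form a closed manifold $M(\Sigma')$ of dimension $R_*(\Sigma')-1\leq2k$.

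Extend these perturbations to a small generic perturbation over $Z$. A bubble carries energy at least $1/a_{\max}>\kappa$, even at a cone point, so none occurs. By the preceding paragraph, a divergent sequence in $M$ loses all of its energy along a single outgoing end $\Sigma'$. What remains is a point of the perturbed moduli space $X(\Sigma')$ of energy zero, with one limit in $\M'_{e'}$ and the other limits trivial. For a generic perturbation, $X(\Sigma')$ is a closed manifold whose map to $\M'_{e'}$ is transverse to that of $M(\Sigma')$. By gluing, the ends of $M$ are collars on the fiber products
\begin{equation}\label{eq:ends}
X(\Sigma')\times_{\M'_{e'}}M(\Sigma').
\end{equation}

A reducible point of $M$ splits $E_j$ as $L^p\oplus L^q$ with $(p-q)^2/4a=\kappa$, so that $|p-q|=e$. In case (b) there is no such splitting. If $j=e$ there is exactly one. As in \cite{FS85}, after a small perturbation its link is $\mathbb{CP}^k$, and the class $w_2$ of the basepoint $\mathrm{SO}(3)$-bundle restricts to the hyperplane class.

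Now evaluate $w_2^k$ on the boundary of the truncated moduli space. The total is zero, and the reducible, if present, contributes $1$. On (\ref{eq:ends}) we may move the basepoint out along the end $\Sigma'$, which shows that $w_2$ is pulled back from $\M'_{e'}$, and hence from $M(\Sigma')$. So (\ref{eq:ends}) contributes zero if $\dim M(\Sigma')<2k$. For $\Sigma'=\Sigma'_l$ it contributes $\epsilon_l\deg_l(j,e_l)$, where $\epsilon_l=\langle w_2^k,[M(\Sigma'_l)]\rangle$.
\end{proof}

\subsection{The index bundle}
We return to a pair $(j,j')$ as in (\ref{eq:cs}). In this subsection and the next, $Z$ may have either orientation.

\begin{lem}\label{lem:sw}
Let $T$ be a finite complex mapping to $\B$. The index bundle on $T$ of the linearization of $F^+$ has total Stiefel-Whitney class $1$.
\end{lem}
\begin{proof}
Let $Z_0\subset Z$ be the union of the ends and of arcs in $W$ joining the end $\Sigma'$ to each other end. The inclusion of $Z_0$ into $Z-\mathrm{int}\,N$ is a homology equivalence. By excision and the Thom isomorphism, orbifold $K$-theory therefore satisfies
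\[ K^*(Z,Z_0)\cong K^*(N,\Sigma)\cong K^*(C). \]
The exact sequence of the pair formed by $C$ and its cone points shows that this group is free and concentrated in even degree. Let $\{y_i\}$ be a basis. Then $K(T\times(Z,Z_0))=\bigoplus K(T)\otimes y_i$.

Framing at infinity on the end $\Sigma'$ gives a universal bundle $\mathbb E$ over $T\times Z$ with determinant $L^j$. Parallel transport along the arcs, together with the triviality of the other limits, trivializes it over $T\times Z_0$. Let $E$ be the constant family given by one of its members, and write
\[ \mathbb E-E=\sum v_i\otimes y_i,\qquad v_i\in K(T). \]
In the representation ring of $\mathrm U(2)$, the complexified trace-free adjoint representation is $1+\psi^2(\mathbb C^2)\otimes\det^{-1}$. Thus
\begin{equation}\label{eq:adams}
\ad_{\mathbb C}\mathbb E-\ad_{\mathbb C}E=\sum\psi^2(v_i)\otimes\big(\psi^2(y_i)L^{-j}\big).
\end{equation}

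The orbifold $N$ is complex in either orientation, being the disk bundle of $L^{-1}$ or of $L$. The corresponding unit section of $\Lambda^+$ extends over $Z$. Indeed, $\Lambda^+$ is trivial over $W$, a map $\Sigma\to S^2$ lifts to $S^3$, and $H^3(W)\to H^3(\Sigma)$ is onto. So $Z$ is almost complex, and the symbol of $d_A^*+d_A^+$ is the real symbol underlying that of the Dolbeault operator $\Omega^{0,1}\to\Omega^{0,0}\oplus\Omega^{0,2}$ with coefficients in $\ad_{\mathbb C}$.

The limiting operators on the ends do not vary over $T$. By excision for families, the index bundle is therefore, up to trivial summands, the real bundle underlying the Dolbeault index of the compactly supported class (\ref{eq:adams}). This index is $K(T)$-linear. So it equals $\sum k_i\psi^2(v_i)=\psi^2(v)$, where the $k_i$ are integers and $v=\sum k_iv_i$. Finally, $c_l(\psi^2v)=2^lc_l(v)$ is even for $l>0$.
\end{proof}

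\subsection{Finite-dimensional approximation}
Choose generators $\gamma_1,\dots,\gamma_q$ of $\pi_1(W)$, based at infinity on the end $\Sigma'$. Holonomy along them is a smooth map $\hol:\B\to\SU(2)^q$. We regard $\SU(2)$ as the $\Q$-variety of unit quaternions. Let $P$ be the following system of polynomial equations on $\SU(2)^q$:
\begin{itemize}
\item the relations in a finite presentation of $\pi_1(W)$;
\item the equations (\ref{eq:traces}) for the generators of $\pi_1(\Sigma)$;
\item the equations stating that the generators of $\pi_1(\Sigma')$ take the values given by $\beta$, and that the generators of the other boundary groups are trivial.
\end{itemize}
Then $\hol$ is a homeomorphism from $X$ to the real zero set of $P$. Below, $\|\cdot\|$ is the weighted Sobolev norm on two-forms.

\begin{lem}\label{lem:est}
Let $A_0\in X$.
\begin{enumerate}[(a)]
\item For $A\in\B$ near $A_0$, we have $|P(\hol A)|=O(\|F_A^+\|)$.
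\item For $v\in\SU(2)^q$ near $\hol A_0$, there is $A\in\B$ near $A_0$ for which both $\|F_A\|$ and $|\hol A-v|$ are $O(|P(v)|)$.
\end{enumerate}
\end{lem}
\begin{proof}
We may work with the adjoint $\mathrm{SO}(3)$-connections, since all signs are determined by proximity to $A_0$.

(a) The operator $d_A$ on anti-self-dual forms is a component of the elliptic operator $d_A+d_A^*:\Omega^-\oplus\Omega^4\to\Omega^3$, which is Fredholm for a small positive weight. Hence $\|F_A^-\|$ is bounded by a multiple of the sum of $\|F_A^-\|_{L^2}$ and the weighted norm, with one derivative fewer, of $d_AF_A^-$. The first term equals $\|F_A^+\|_{L^2}$ by (\ref{eq:iso}), and $d_AF_A^-=-d_AF_A^+$ by the Bianchi identity. So $\|F_A\|=O(\|F_A^+\|)$.

Each equation in $P$ holds on $X$ because of a fixed homotopy in $Z$, which moves a loop to a point, to a cone point, or out along an end. The failure of the equation at $A$ is bounded by a multiple of the integral of $|F_A|$ over this homotopy. Because of the exponential weight, this integral is $O(\|F_A\|)$.

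(b) Put $\epsilon=|P(v)|$. Build $Z$ from its ends and from neighborhoods of its cone points by attaching handles of index at least one. Let $Z_1$ be the result of attaching the one-handles. Its orbifold fundamental group is the free product of the groups of the ends, the isotropy groups, and a free group. Represent each generator by a word in the $\gamma_i$, and evaluate these words at $v$. After changing the values by $O(\epsilon)$, we may assume that they are exactly $\beta$ or $\theta$ on the ends, and exactly in the prescribed conjugacy classes at the cone points. They then define a flat connection on $Z_1$. Its holonomy along any fixed loop is within $O(\epsilon)$ of the value at $v$ of any fixed word representing the same element of $\pi_1^{\mathrm{orb}}(Z)$.

Attach the remaining handles in order. On each attaching region, the connection built so far has curvature $O(\epsilon)$, with all derivatives, and holonomy $1+O(\epsilon)$. So its connection form is $O(\epsilon)$ in a suitable gauge, and we extend it over the handle with a cutoff function. This gauge may be taken close to one in which $A_0$ is trivial on the handle. The resulting connection is then close to $A_0$ and flat on the ends, and it has the required properties.
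\end{proof}

For $\nu\geq1$, let $V=\SU(2)^q\times\mathbb A^\nu$, with coordinates $(v,\mu)$. Let $\X\subset V$ be the subscheme defined by $\tilde P(v,\mu)=(P(v),\mu)$.

\begin{prop}\label{prop:model}
Suppose that $X\neq\emptyset$. For all large $\nu$, a neighborhood of $\X(\R)$ in $V(\R)$ carries a vector bundle $\mathcal F$ of rank $\dim V-\ind(j,j')$ with $w(\mathcal F)=1$, and a smooth section $S$ with $|S|\asymp|\tilde P|$. If the index is zero, the mod $2$ number of zeros of a perturbation of $S$ is $\deg(j,j')$.
\end{prop}
\begin{proof}
Since $X$ is compact, we can choose sections $\eta_1,\dots,\eta_\nu$ of the bundle of self-dual forms over $\B$ which span the cokernel of the linearization at each point of $X$. Near $X\times\{0\}$, the set
\[ T=\{(A,\lambda)\in\B\times\R^\nu\mid F_A^+=\textstyle\sum\lambda_i\eta_i(A)\} \]
is a manifold of dimension $\nu+\ind(j,j')$. Its tangent bundle is stably the index bundle, so after shrinking $T$ we have $w(T)=1$ by Lemma \ref{lem:sw}. When the index is zero, $\deg(j,j')$ is the number of zeros of a perturbation of $\lambda:T\to\R^\nu$.

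The map $(\hol,\lambda):T\to V(\R)$ is injective on $X\times\{0\}$. It is also an immersion there. To see this, note that a vector in the kernel of its derivative is a decaying one-form $\alpha$ with $d_A^+\alpha=0$. Integration by parts gives $d_A\alpha=0$. Since $\alpha$ does not change the holonomy to first order, its class in $H^1(Z,\Sigma';\ad A)$ vanishes, and so $\alpha$ is tangent to the gauge orbit.

After shrinking again, we may thus regard $T$ as a submanifold of $V(\R)$. Let $\mathcal N$ be its normal bundle and $p$ the projection of a tubular neighborhood. Put $\mathcal F=p^*(\R^\nu\oplus\mathcal N)$. Let $S$ be the section whose components are $\lambda\circ p$ and the normal displacement. Then $\mathcal F$ has the stated rank, and $S$ has the same count of zeros as $\lambda$. Since $V(\R)$ is parallelizable, $w(\mathcal F)=w(T)^{-1}=1$.

It remains to compare $S$ with $\tilde P$. Take $z=(v,\mu)$ near $\X(\R)$, and write $p(z)=(A,\lambda)$. Then $|S(z)|\asymp|\lambda|+\mathrm{dist}(z,T)$. Lemma \ref{lem:est}(a) gives $|\tilde P(p(z))|=O(|\lambda|)$, so $|\tilde P(z)|=O(|S(z)|)$.

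Conversely, apply Lemma \ref{lem:est}(b) to $v$, obtaining a connection $A_1$. By the implicit function theorem, $(A_1,0)$ lies within $O(|P(v)|)$ of a point of $T$. The image of this point is within $O(|P(v)|)$ of $(v,0)$. Hence $\mathrm{dist}(z,T)=O(|\tilde P(z)|)$, and then $|\lambda|\leq|\mu|+O(\mathrm{dist}(z,T))=O(|\tilde P(z)|)$. The constants are uniform because $X$ is compact.
\end{proof}

\subsection{Galois invariance}
The next statement contains Theorem \ref{thm:galoisintro}.

\begin{thm}\label{thm:galois}
Let $j$ and $j'$ be full and satisfy (\ref{eq:cs}), with $\ind(j,j')=0$ and $\deg(j,j')=1$. Then $n\leq n'$. If $n=n'$, then for every $u>0$ prime to $2aa'$ with $\M'_{uj'}\neq\emptyset$, we have
\[ \M_{uj}\neq\emptyset,\qquad \ind(uj,uj')=0,\qquad \deg(uj,uj')=1. \]
\end{thm}
\begin{proof}
Let $k=\Q(\cos(\pi/aa'))$, and let $\sigma_u:k\to\R$ send $\cos(\pi/aa')$ to $\cos(\pi u/aa')$. This embedding turns the equations (\ref{eq:traces}) for $j$ and $j'$ into those for $uj$ and $uj'$.

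Let $\mathcal R$ be the $k$-variety of homomorphisms $\pi_1(\Sigma')\to\SU(2)$ satisfying (\ref{eq:traces}) for $j'$. Over $\mathbb C$ it contains no reducible representations, since $\pi_1(\Sigma')$ is perfect. So it is a principal $\mathrm{PGL}_2$-bundle over a character variety of the punctured sphere with generic semisimple conjugacy classes. Such character varieties are smooth and connected \cite{HLRV}. Thus $\mathcal R$ is smooth and geometrically irreducible.

Let $K$ be the function field of $\mathcal R$, and let $\beta:\pi_1(\Sigma')\to\SU(2)(K)$ be the tautological representation. If $\M'_{uj'}\neq\emptyset$, the real points of $\mathcal R$ over $\sigma_u$ form a nonempty manifold of full dimension. The countably many proper $k$-subvarieties do not cover it. A point outside them extends $\sigma_u$ to an embedding $\iota_u:K\to\R$, which takes $\beta$ into $\M'_{uj'}$.

Using this $\beta$, the equations $\tilde P$ define a scheme $\X\subset V$ over $K$. Under $\iota_u$ it becomes the scheme of Proposition \ref{prop:model} for the pair $(uj,uj')$. Fix $u$, and take $\nu$ large enough for both embeddings $\iota_1,\iota_u$ and both orientations of $Z$. Fix a Segre number $s(\X)$.

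Apply Lemma \ref{lem:segre} and Proposition \ref{prop:model} at $\iota_1$. They give $s(\X)=\deg(j,j')=1$. With the opposite orientation they then give $\overline{\ind}(j,j')\leq0$, and so $n\leq n'$ by (\ref{eq:sum}).

Now apply them at $\iota_u$. Since $s(\X)=1$, the scheme $\X$ has real points, so $\M_{uj}\neq\emptyset$. For the same reason, both $\ind(uj,uj')$ and $\overline{\ind}(uj,uj')$ are nonpositive. If $n=n'$, both vanish by (\ref{eq:sum}). Then $\deg(uj,uj')=s(\X)=1$.
\end{proof}

\section{Recovering the multiplicities}\label{sec:arith}
\subsection{Companions}
In this section $\|y\|$ denotes the distance from $y$ to $\Z$. The following definition records the identities that come from Theorem \ref{thm:galois} and (\ref{eq:ind}).

\begin{defn}\label{def:comp}
Let $\Sigma$ and $\Sigma'$ be tame, with the same number of singular fibers. We call $\Sigma'$ a \emph{companion} of $\Sigma$ if $e\leq e'$, $e^2/a=e'^2/a'$, and
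\begin{equation}\label{eq:comp}
G_{ue}(x)=G_{ue'}(x')
\end{equation}
for every $u>0$ prime to $2aa'$ with $\M'_{ue'}\neq\emptyset$. Let $\mathcal S$ be the set of tame spheres that are not companions of any other sphere.
\end{defn}

To use (\ref{eq:comp}) we need a supply of nonempty components.

\begin{lem}\label{lem:unitary}
Let $j$ be full and $\delta>0$. If $\|jx_1\|>\delta$, and $\|jx_k-\frac12\|\leq\delta/n$ for $k\geq2$, then $\M_j\neq\emptyset$.
\end{lem}
\begin{proof}
Identify $\SU(2)$ with the unit sphere. Both $1$ and $-1$ are products of $n-1\geq2$ elements of trace zero. So as $g_2,\dots,g_n$ range over the conjugacy classes (\ref{eq:traces}), their product comes within $\pi\delta$ of both $1$ and $-1$. The set of these products is connected and invariant under conjugation. It therefore contains every element at distance more than $\pi\delta$ from $\pm1$, and in particular $g_1^{-1}h^b$.
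\end{proof}

\begin{prop}\label{prop:rigid}
Fix $n$, a bound $e_0$, and a compact set $\Xi\subset\R/\Z$ of irrational numbers. There is a $\Lambda$ with the following property. Let $\Sigma'$ be tame, with $n$ singular fibers and $e'\leq e_0$. Suppose that each $a'_k$ is divisible exactly once by some prime $p_k>\Lambda$, and that each $x'_k$ is within $1/\Lambda$ of $\Xi$. Then $\Sigma'\in\mathcal S$.
\end{prop}
\begin{proof}
If not, there is a sequence of such spheres $\Sigma'$, with $\Lambda\to\infty$, each a companion of some $\Sigma\neq\Sigma'$. We suppress the index of the sequence and pass to subsequences freely. We may assume that $e$ and $e'$ are constant and that $x$ and $x'$ converge. Each $p_k$ divides $a=a'e^2/e'^2$ exactly once. Number the $a_i$ so that $p_1\mid a_1$. We will show that $x_1=x'_1$, so that $a_1=a'_1$. The same argument applies to each $a'_k$, and gives the contradiction $\Sigma=\Sigma'$.

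Let $\xi=\lim x_1$ and $\xi'=\lim x'_1$, so that $\xi'$ is irrational. Put $y=ex_1$ and $y'_k=e'x'_k$. Choose $\delta>0$ with $\delta<1/(100e_0)$ and $2\delta<\min(\|\xi'\|,\|2\xi'\|)$. By Dirichlet's theorem there is a positive multiple $m$ of $6$ such that eventually $\|my'_k\|<\delta/2n$ for all $k$. Call $u>0$ \emph{admissible} if $u(u+m)$ is prime to $2aa'$ and
\begin{equation}\label{eq:window}
\|uy'_k-\tfrac12\|\leq\delta/2n\qquad\text{for }k\geq2.
\end{equation}
By \emph{changing $u$ at $p_k$} we mean adding a multiple of $2aa'/p_k^2$. This moves $uy'_k$ through a coset of $p_k^{-1}\Z/\Z$ and fixes the other $uy'_l$. The coprimality condition excludes at most two points of the coset. So (\ref{eq:window}) can always be arranged by changing $u$ at $p_2,\dots,p_n$.

\emph{Step 1: comparing jumps.}
The contribution of $x_1$ to $G_{(u+m)e}(x)-G_{ue}(x)$ is $\psi(uy)$, where
\[ \psi(Y)=\sum_{l=0}^{me}w_l\saw{Y+lx_1},\qquad (w_0,\dots,w_{me})=(1,2,\dots,2,1). \]
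Define $\psi'$ and $w'_l$ in the same way from $e'$ and $x'_1$. If $u$ is admissible and $\|uy'_1\|>2\delta$, then (\ref{eq:comp}) holds for both $u$ and $u+m$, by Lemma \ref{lem:unitary}.

Change $u$ at $p_1$, by adding $u_1$. This fixes $ux_k$ and $ux'_k$ modulo $\Z$ for $k\geq2$. By (\ref{eq:b}),
\[ e\,u_1y\equiv-u_1e^2/a=-u_1e'^2/a'\equiv e'\,u_1y'_1 \mod\Z. \]
So $(uy,uy'_1)$ moves by $(e't,et)$, where $t\in p_1^{-1}\Z/\Z$ is arbitrary. Subtracting (\ref{eq:comp}) for $u$ from (\ref{eq:comp}) for $u+m$, we find that
\[ \psi(uy+e't)-\psi'(uy'_1+et) \]
has the same value at all $t\in p_1^{-1}\Z/\Z$ with $\|uy'_1+et\|>2\delta$, with at most two exceptions.

Let $(Y,Y')\in(\R/\Z)^2$ be any subsequential limit of $(uy,uy'_1)$, for admissible $u$. Since $p_1\to\infty$, the two limiting piecewise linear functions of $t$ have the same jumps on
\[ I=\{t\in\R/\Z\mid \|Y'+et\|>2\delta\}. \]
That is, $J(t)=J'(t)$ for $t\in I$, where
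\[ J(t)=\sum_{l\,:\,Y+e't+l\xi=0}w_l,\qquad J'(t)=\sum_{l\,:\,Y'+et+l\xi'=0}w'_l. \]

\emph{Step 2: $e=e'$.}
For $l=1,2$, choose $t_l$ with $Y'+et_l+l\xi'=0$. Then $t_l\in I$, so $J(t_l)>0$. Hence $e'(t_1-t_2)\in\Z\xi$, while $e(t_1-t_2)=\xi'$. It follows that $\xi$ is irrational.

Consequently $J(t)=w_0=1$ at each solution of $Y+e't=0$. On $I$, however, $J'$ is even, because the terms $l=0$ and $l=me'$ occur outside $I$. So all $e'$ solutions satisfy $\|Y'+et\|\leq2\delta$. They are spaced $1/e'$ apart, which gives $\|e/e'\|\leq4\delta<1/e'$. Thus $e'\mid e$. Since $e\leq e'$, we have $e=e'$ and $a=a'$. The inequality just obtained, and the fact that $J(t_1)>0$, now read
\begin{equation}\label{eq:limits}
\|Y'-Y\|\leq2\delta,\qquad Y'-Y\in\{l\xi-\xi'\mid 0\leq l\leq me\}.
\end{equation}

\emph{Step 3: $y=y'_1$ in $\R/\Z$.}
Suppose that $p_k\mid a_1$ along a subsequence, for some $k\geq2$. Changing $u$ at $p_k$ then fixes $uy'_1$, and moves $uy$ and $uy'_k$ by equal amounts. Letting $uy'_k$ run through the interval (\ref{eq:window}) gives infinitely many limits $Y'-Y$, contrary to (\ref{eq:limits}). So we may assume that $p_2,\dots,p_n$ do not divide the order $D$ of $y'_1-y$. Neither does $p_1$, since by (\ref{eq:b}) the $p_1$-primary parts of $x_1$ and $x'_1$ in $\Q/\Z$ agree. Therefore every residue $u$ modulo $D$ with $u(u+m)$ prime to $D$ has an admissible representative.

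Consider the average of $\exp(2\pi iu(y'_1-y))$ over these residues. It is a product of factors, one for each prime power $\ell^r$ exactly dividing $D$. The factor is zero if $r\geq2$. If $r=1$ and $\ell\mid m$, it is $-1/(\ell-1)$. If $r=1$ and $\ell\nmid m$, then $\ell\geq5$, and the factor has absolute value at most $2/(\ell-2)$. So if $D>1$, the average has real part at most $2/3$, and some admissible $u$ has $\|u(y'_1-y)\|>1/10$. By (\ref{eq:limits}) this happens only finitely often. Thus eventually $D=1$.

\emph{Step 4: $x_1=x_1'$.}
By Step 3, $\tau=x_1-x'_1$ lies in $e^{-1}\Z/\Z$, and we may assume that it is constant. Also $Y=Y'$, so (\ref{eq:limits}) gives $\xi'=l(\xi'+\tau)$ for some $l$. As $\xi'$ is irrational, $l=1$ and $\tau=0$.
\end{proof}

\subsection{The density of $\mathcal S$}
Let $\mathbb T\subset(\R/\Z)^n$ be the subtorus on which the coordinates sum to zero, with its Haar probability measure.

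\begin{lem}\label{lem:equi}
As $B\to\infty$, the points $x$ attached to the pairwise coprime tuples in $[2,B]^n$ become equidistributed with respect to the measure on $\mathbb T$.
\end{lem}
\begin{proof}
We use the following estimate of Bourgain and Garaev \cite[Theorem 5]{BG}. Fix $\gamma>0$, and let $\bar v$ denote the inverse of $v$ modulo $q$. Then, as $q\to\infty$,
\begin{equation}\label{eq:BG}
\sum_{v\leq H,\ (v,q)=1}\exp(2\pi ic\bar v/q)=o(H),
\end{equation}
uniformly for $H>q^\gamma$ and $c$ prime to $q$.

Pairwise coprime tuples make up a positive proportion of $[2,B]^n$, and $\sum x_i\equiv-1/a$ tends to zero on almost all of them. By Weyl's criterion it is enough to show that the sum of $\exp(2\pi i\sum k_ix_i)$ over the tuples is $o(B^n)$, for each nonzero $k\in\Z^n$ with $k_n=0$.

Fix $a_1,\dots,a_{n-1}$, and let $Q$ be their product. By the definition of $x_i$, we have $\sum k_ix_i\equiv c\,\bar a_n/q$. Here $q=\prod_{i<n}a_i/\gcd(a_i,k_i)$, and $c$ is prime to $q$ and independent of $a_n$. Discarding $o(B^n)$ tuples, we may assume that $B^{1/2}\leq q\leq B^{n-1}$. By M\"obius inversion, the sum over $a_n\leq B$ prime to $Q$ is
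\[ \sum_{f\mid Q,\ (f,q)=1}\mu(f)\sum_{v\leq B/f,\ (v,q)=1}\exp(2\pi ic\bar f\bar v/q). \]
For fixed $f_0$, the terms with $f\leq f_0$ are $o(B)$ by (\ref{eq:BG}). Every other term is at most $B/f$. A squarefree $f$ with $\omega(f)$ prime factors divides $Q$ for at most $(n-1)^{\omega(f)}B^{n-1}/f$ choices of $a_1,\dots,a_{n-1}$. So these terms contribute at most $B^n\sum_{f>f_0}(n-1)^{\omega(f)}f^{-2}$ in all. This series converges, and we let $f_0\to\infty$.
\end{proof}

The formula (\ref{eq:G}) defines $G_j$ on all of $(\R/\Z)^n$.

\begin{lem}\label{lem:ae}
For almost every $x\in\mathbb T$, there is a $j$ with $G_j(x)>0$.
\end{lem}
\begin{proof}
Let $\phi(j,\xi)=\sum_{l=1}^j\saw{l\xi}$, so that $G_j(x)=2\sum_i\phi(j,x_i)+O(1)$. Write $c_r$ and $p_r/q_r$ for the partial quotients and convergents of $\xi\in(0,1)$. We use the following classical facts \cite{Kh},\cite{Kh35},\cite{KN}.
\begin{enumerate}[(i)]
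\item If $j<q_r$, then $\phi(j,\xi)=O(c_1+\dots+c_r)$.
\item The ratio $(c_1+\dots+c_r)/(r\log r)$ converges in measure to a constant.
\item For almost every $\xi$, we have $\log q_r=O(r)$.
\item For almost every $\xi$, we have $c_{r+1}\geq r\log r\log\log r$ for infinitely many odd $r$. This is a case of the Borel-Bernstein theorem.
\end{enumerate}
Since $q_r\geq2^{(r-1)/2}$, facts (i) and (ii) show that $\phi(j_r,\cdot)/(r\log r)$ is bounded in measure, for any fixed sequence with $\log j_r=O(r)$.

Fix $x_1$ satisfying (iii) and (iv), and take $r$ as in (iv). Then $x_1=p_r/q_r-\epsilon$, with $0<\epsilon<1/(c_{r+1}q_r^2)$. Let $k=\lfloor c_{r+1}/4\rfloor$ and $j_r=kq_r$. For $1\leq l\leq j_r$, the value $\saw{lx_1}$ is $\saw{lp_r/q_r}-l\epsilon$ if $q_r\nmid l$, and $\frac12-l\epsilon$ otherwise. Hence
\[ \phi(j_r,x_1)\geq k/2-\epsilon j_r^2\geq k/4. \]
Thus $\phi(j_r,x_1)/(r\log r)\to\infty$ along these $r$, and $\log j_r=O(r)$. Because $n\geq3$, each of $x_2,\dots,x_n$ is uniformly distributed conditionally on $x_1$. So the conditional probability that $G_{j_r}(x)>0$ tends to one. Fubini's theorem completes the proof.
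\end{proof}

\begin{prop}\label{prop:density}
The set $\mathcal S$ has density one for every $n\geq3$.
\end{prop}
\begin{proof}
Let $\epsilon>0$. By Lemma \ref{lem:ae}, there are $e_0$ and a compact set $\Xi$ of irrational numbers such that the conditions
\[ \max_{j\leq e_0}G_j(x)>0,\qquad x_1,\dots,x_n\in\Xi \]
define a subset of $\mathbb T$ of measure greater than $1-\epsilon$. Take $\Lambda\geq e_0^2$ as in Proposition \ref{prop:rigid}. The functions $G_j$ are continuous at points with irrational coordinates. So this subset has an open neighborhood in $(\R/\Z)^n$ on which $\max_{j\leq e_0}G_j>0$, and on which every $x_i$ is within $1/\Lambda$ of $\Xi$. By Lemma \ref{lem:equi}, the spheres with $x$ in this neighborhood have lower density at least $1-\epsilon$.

Almost every integer is divisible exactly once by some prime greater than $\Lambda$, so we may assume this of each $a_i$. Then every $j\leq e_0$ is full, and $G_j(x)>0$ implies $R(j)>0$. Hence $e\leq e_0$, and the sphere is tame. It lies in $\mathcal S$ by Proposition \ref{prop:rigid}.
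\end{proof}

\section{Applications and Examples}\label{sec:app}
\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:density}, only linear independence remains. A nontrivial relation among the members of $\mathcal S$ gives a homology ball bounded by a connected sum. Attaching three-handles, we obtain a manifold $W$ as in Section \ref{sec:flat}. Its boundary components lie in $\mathcal S$, and no sphere is both incoming and outgoing.

Choose a boundary component $\Sigma$ by first minimizing $\kappa$, then maximizing $R_*$, then maximizing $n$, and then minimizing $e$. Orient $W$ so that $\Sigma$ is incoming. By Proposition \ref{prop:exist}(a), there is an outgoing $\Sigma'$ with the same $\kappa$ and $R_*$, and with $\deg(e,e')=1$. Theorem \ref{thm:galois} gives $n\leq n'$. By the choice of $\Sigma$, it follows that $n=n'$ and $e\leq e'$. The rest of Theorem \ref{thm:galois}, together with (\ref{eq:ind}), now shows that $\Sigma'$ is a companion of $\Sigma$. Since $\Sigma'\neq\Sigma$, this contradicts $\Sigma'\in\mathcal S$.
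\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:class}]
Let $W$ be a homology cobordism between spheres $\Sigma$ and $\Sigma'$ with $R>0$, so that $e=e'=1$. Order the two spheres as in the previous proof. As there, we obtain $a=a'$ and $n=n'$. Proposition \ref{prop:exist} has $r=1$, and part (a) gives $\epsilon_1=\deg(1,1)=1$.

Fix $k$, and choose $u>0$ with
\[ u\equiv-1\bmod 2a'_k,\qquad u\equiv1\bmod 2a/a'_k. \]
Then $u^2\equiv1\bmod 4a$ and $\M'_u=\M'_1$. By Theorem \ref{thm:galois}, $\M_u$ is nonempty, $\ind(u,1)=0$, and $\deg(u,1)=1$. In particular $G_u(x)=G_1(x')=G_1(x)$. Proposition \ref{prop:exist}(b) therefore forces $\M_u=\M_1$.

Comparing traces gives $u\omega_i\equiv\pm\omega_i\bmod 2a_i$ for each $i$. Since $u$ is odd and $\omega_i$ is prime to $a_i$, this means $u\equiv\pm1\bmod 2a_i$. So $a_i$ divides one of the coprime integers $(u+1)/2$ and $(u-1)/2$. These are multiples of $a'_k$ and of $a/a'_k$, respectively. Hence each $a_i$ either divides $a'_k$ or is prime to it, and $a'_k$ is a product of some of the $a_i$. This holds for every $k$. As $n=n'$, the two spheres have the same multiplicities.
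\end{proof}

By (\ref{eq:b}), the condition $R>0$ fails exactly when $x_1+\dots+x_{n-1}<1$. So Lemma \ref{lem:equi} gives the density $1-1/(n-1)!$ stated in the Introduction.

\begin{proof}[Proof of Corollary \ref{cor:ex}]
The two spheres have $x=(\frac12,\frac23,\frac{29}{35})$ and $x=(\frac23,\frac37,\frac9{10})$. In both cases $a=210$ and $b=2$, so $R=1$. They are not homology cobordant by Theorem \ref{thm:class}, and they have the same invariants $r_s$ by \cite{NST}.

The sphere $\Sigma(2,3,35)$ is of projective type in the sense of \cite{Sto}, with $d=2$ and $\bar\mu=0$. For $\Sigma(3,7,10)$, the successive local extrema of N\'emethi's function $\tau$ \cite{Nem} are
\[ 0,1,-3,-2,-4,-3,-4,-3,-4,-3,-4,-2,-3,1,0. \]
Its plumbing has $15$ vertices, and the squares of the canonical class and the Wu class are $-39$ and $-15$. So this sphere is also of projective type, with $d=(-39+15)/4+8=2$ and $\bar\mu=0$. For spheres of projective type, $d$ and $\bar\mu$ determine the chain local equivalence class \cite{Sto}.
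\end{proof}

\begin{rmk}
We have not determined all relations among Seifert spheres. Our argument says nothing about spheres that are not tame, such as $\Sigma(2,3,6k+1)$. We also do not know whether a tame sphere can be a companion of a different one. If it cannot, then the proof of Theorem \ref{thm:main} shows that all tame spheres are linearly independent.
\end{rmk}

\begin{thebibliography}{99}
\bibitem{BH} A. Borel and A. Haefliger, \emph{La classe d'homologie fondamentale d'un espace analytique}, Bull. Soc. Math. France 89 (1961).
\bibitem{BJ} D. Borisov and D. Joyce, \emph{Virtual fundamental classes for moduli spaces of sheaves on Calabi-Yau four-folds}, Geom. Topol. 21 (2017).
\bibitem{BG} J. Bourgain and M. Z. Garaev, \emph{Kloosterman sums in residue rings}, Acta Arith. 164 (2014); arXiv:1309.1124.
\bibitem{CH} A. Casson and J. Harer, \emph{Some homology lens spaces which bound rational homology balls}, Pacific J. Math. 96 (1981).
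\bibitem{Dae} A. Daemi, \emph{Chern-Simons functional and the homology cobordism group}, Duke Math. J. 169 (2020).
\bibitem{DHST} I. Dai, J. Hom, M. Stoffregen and L. Truong, \emph{An infinite-rank summand of the homology cobordism group}, Duke Math. J. 172 (2023).
\bibitem{DS} I. Dai and M. Stoffregen, \emph{On homology cobordism and local equivalence between plumbed manifolds}, Geom. Topol. 23 (2019).
\bibitem{Don} S. K. Donaldson, \emph{Floer homology groups in Yang-Mills theory}, Cambridge University Press, 2002.
\bibitem{Erd} P. Erd\H{o}s, \emph{Some remarks on number theory}, Riveon Lematematika 9 (1955).
\bibitem{FS85} R. Fintushel and R. Stern, \emph{Pseudofree orbifolds}, Ann. of Math. 122 (1985).
\bibitem{FS90} R. Fintushel and R. Stern, \emph{Instanton homology of Seifert fibred homology three spheres}, Proc. London Math. Soc. 61 (1990).
\bibitem{Fuk} K. Fukaya, \emph{Floer homology of connected sum of homology 3-spheres}, Topology 35 (1996).
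\bibitem{Fur} M. Furuta, \emph{Homology cobordism group of homology 3-spheres}, Invent. Math. 100 (1990).
\bibitem{FuSt} M. Furuta and B. Steer, \emph{Seifert fibred homology 3-spheres and the Yang-Mills equations on Riemann surfaces with marked points}, Adv. Math. 96 (1992).
\bibitem{Guo} G.-Y. Guo, \emph{Yang-Mills fields on cylindrical manifolds and holomorphic bundles I, II}, Comm. Math. Phys. 179 (1996).
\bibitem{HLRV} T. Hausel, E. Letellier and F. Rodriguez-Villegas, \emph{Arithmetic harmonic analysis on character and quiver varieties II}, Adv. Math. 234 (2013); arXiv:1109.5202.
\bibitem{Kh} A. Khinchin, \emph{Continued fractions}, University of Chicago Press, 1964.
\bibitem{Kh35} A. Khinchin, \emph{Metrische Kettenbruchprobleme}, Compositio Math. 1 (1935).
\bibitem{KN} L. Kuipers and H. Niederreiter, \emph{Uniform distribution of sequences}, Wiley, 1974.
\bibitem{Law} T. Lawson, \emph{Invariants for families of Brieskorn varieties}, Proc. Amer. Math. Soc. 99 (1987).
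\bibitem{LS} J. Lee and O. \c{S}avk, \emph{On homology spheres of the trivial local equivalence class}, arXiv:2508.15384.
\bibitem{MNT} B. Mares, Y. Nozaki and M. Taniguchi, \emph{The homology cobordism group is not generated by graph homology 3-spheres}, arXiv:2609.15415.
\bibitem{MMR} J. Morgan, T. Mrowka and D. Ruberman, \emph{The $L^2$-moduli space and a vanishing theorem for Donaldson polynomial invariants}, International Press, 1994.
\bibitem{MOY} T. Mrowka, P. Ozsv\'ath and B. Yu, \emph{Seiberg-Witten monopoles on Seifert fibered spaces}, Comm. Anal. Geom. 5 (1997).
\bibitem{Nem} A. N\'emethi, \emph{On the Ozsv\'ath-Szab\'o invariant of negative definite plumbed 3-manifolds}, Geom. Topol. 9 (2005).
\bibitem{NZ} W. Neumann and D. Zagier, \emph{A note on an invariant of Fintushel and Stern}, Lecture Notes in Math. 1167, Springer, 1985.
\bibitem{NST} Y. Nozaki, K. Sato and M. Taniguchi, \emph{Filtered instanton Floer homology and the homology cobordism group}, J. Eur. Math. Soc. 26 (2024).
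\bibitem{Savk} O. \c{S}avk, \emph{A survey of the homology cobordism group}, Bull. Amer. Math. Soc. 61 (2024).
\bibitem{Sie} B. Siebert, \emph{Virtual fundamental classes, global normal cones and Fulton's canonical classes}, in Frobenius manifolds, Vieweg, 2004.
\bibitem{Sto} M. Stoffregen, \emph{Pin(2)-equivariant Seiberg-Witten Floer homology of Seifert fibrations}, Compos. Math. 156 (2020).
\end{thebibliography}
\end{document}
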